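# First passage percolation on Ginzburg–Landau interfaces: convergence to the Liouville quantum gravity metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\phi$ be the Ginzburg–Landau interface on $\mathbb Z^2$ with a uniformly convex potential, and give each vertex $v$ the weight $e^{\xi\phi(v)}$. We prove that for every $\gamma\in(0,2)$ and $\xi=\gamma/d_\gamma$, the resulting first passage metric converges after deterministic rescaling to the $\gamma$-Liouville quantum gravity (LQG) metric. The convergence is locally uniform and holds jointly with the convergence of $\phi$ to the Gaussian free field. In particular, neither the distance exponent nor the limiting geometry depends on the potential. The main step is a rigidity theorem: a subsequential limit which satisfies an upper bound for crossing costs is a constant multiple of the LQG metric.

## 1 Introduction

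### 1.1 Overview

Let $h$ be a Gaussian free field (GFF) on $\mathbb C$ and let $\gamma\in(0,2)$. In $\gamma$-Liouville quantum gravity, areas are measured with the formal density $e^{\gamma h}$ and lengths with the formal density $e^{\xi h}$. Here
$$\xi=\gamma/d_\gamma,\qquad\text{and we also set}\qquad Q=2/\gamma+\gamma/2>2 .$$
The number $d_\gamma$ is the fractal dimension studied by Ding and Gwynne [DG20], who showed that it governs several discrete and continuum notions of distance. The LQG metric $D_h$ was later constructed in [DDDF20, DFGPS20, GM21]. It is the limit of Liouville first passage percolation (LFPP), in which $h$ is mollified before it is exponentiated.

The GFF is also the scaling limit of many lattice interfaces which are not Gaussian. This leads to the following universality problem.

> If such an interface is exponentiated directly on the lattice, do the resulting distances converge to the LQG metric?

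A central limit theorem for the interface does not answer this question. Every scale down to the lattice spacing contributes to the length of a path, and shortest paths seek out atypical values of the field. Even for Gaussian fields, a bounded change in the covariance can change the distance exponent [DZ18].

We give a positive answer for Ginzburg–Landau fields with uniformly convex potential, throughout the range $\gamma\in(0,2)$.

### 1.2 Main results

Let $\mathcal V:\mathbb R\to\mathbb R$ be an even $C^2$ function such that $\mathcal V''$ is Lipschitz and lies between two positive constants. Let $\phi$ be sampled from the ergodic zero-tilt gradient Gibbs measure on $\mathbb Z^2$ with formal Hamiltonian
$$\sum_{u\sim v}\mathcal V(\phi(u)-\phi(v))$$
(see [FS97]). The field $\phi$ is defined modulo an additive constant, and on large scales it converges to a multiple of the GFF. We rescale the heights so that the limit has covariance $-\log|x-y|_2$. This preserves the assumptions on $\mathcal V$.

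To fix the additive constant at scale $r$, we subtract a weighted average $\phi_r(0)$ of $\phi$ at distance of order $r$ from the origin, defined in Section 2.3. For $x,y\in\mathbb C$, put
$$\phi^r(x)=\phi(\lfloor rx\rfloor)-\phi_r(0),\qquad d^r(x,y)=\inf_P\sum_{v\in P}e^{\xi(\phi(v)-\phi_r(0))}.$$
The infimum is over nearest-neighbor paths from $\lfloor rx\rfloor$ to $\lfloor ry\rfloor$.

**Theorem 1.1 (Convergence to the LQG metric).** *For every such $\mathcal V$ and every $\gamma\in(0,2)$, there are deterministic constants $\mathfrak a_r$, regularly varying with index $\xi Q$, such that*
$$(\phi^r,\ \mathfrak a_r^{-1}d^r)\longrightarrow(h,\ D_h)\qquad\text{in law as }r\to\infty .$$
*The first coordinate converges in $H^{-2}_{\rm loc}(\mathbb C)$, and the second converges uniformly on compact subsets of $\mathbb C\times\mathbb C$.*

Since $d_{\sqrt{8/3}}=4$ by [DG20], we obtain an explicit exponent at one value of $\xi$.

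**Corollary 1.2 (Universality of the exponent).** *For fixed $x\ne y$, we have $\log d^r(x,y)/\log r\to\xi Q$ in probability. For $\xi=1/\sqrt6$ the limit is $5/6$, whatever the potential.*

We do not obtain a rate of convergence, and we do not show that $r^{-\xi Q}\mathfrak a_r$ converges.

### 1.3 Discussion of the proof

Our starting point is the method which [DG20] uses to compare LFPP with Liouville graph distance. One covers a path for the first distance by boxes. In each box, both distances equal an explicit function of the coarse field times a local random factor. One then replaces the path box by box with a path for the second distance. In this way, information about a known model passes to an unknown one.

We take $D_h$ as the known model. In a box of size $s$ centered at $z$, the common coarse factor is $s^{\xi Q}e^{\xi h_s(z)}$. The comparison in [DG20] loses a subpolynomial factor, whereas we need to remove the loss entirely. We do this in three steps.

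- **Limits without tightness.** We encode lattice paths by a random closed set, which always has subsequential limits. These limits have a Markov property, because $\Delta\phi$ decouples at macroscopic distances.
- **Rigidity.** Suppose a limit is bounded above by $C_*D_h$, with $C_*$ optimal. If it had shortcuts at a positive density of scales, then LQG geodesics would pass through enough of them to lower $C_*$. Without shortcuts, the box-by-box comparison gives the matching lower bound.
- **Induction on scales.** A pigeonhole argument produces some scales at which the upper bound holds. Rigidity then propagates it to all large scales.

Sections 3 and 4 use only four properties of $\phi$: stationarity, the central limit theorem, a crude bound on its maximum, and the decoupling of $\Delta\phi$.

### 1.4 Related works

For the discrete GFF, Ding and Dunlap [DD19] obtained subsequential limits for small $\xi$, and Ang [A19] identified the distance exponent. The convergence theorem of Gwynne and Miller [GM21] concerns the mollified continuum GFF. Their uniqueness theorem assumes tightness and exact Weyl scaling, and neither is available in advance here. A recent preprint [O26] announces metric convergence for FK-weighted and tree-weighted planar maps; we do not use it.

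For Ginzburg–Landau fields, the central limit theorem is due to Naddaf and Spencer [NS97]; see also [GOS01]. Miller [M11] proved the harmonic coupling on which we rely, and Belius and Wu [BW20] found the leading order of the maximum. Biskup, Ding and Goswami [BDG20] singled out these fields as the natural non-Gaussian setting for the related problem of effective resistances. For non-quadratic $\mathcal V$, we know of no earlier determination of the distance exponent or of the scaling limit.

Several techniques below come from other papers.

- Covering by good annuli at many scales comes from [GM20, GM21, DG23a].
- Optimal comparison constants, and steering geodesics with bump functions, come from [GM21]. A counting version appears in [DG23b].
- Lemma 5.1 follows the multiscale use of Miller's coupling in [BW20].
- The rest of Section 5 adapts the percolation and chaining argument of [DG20, Section 3.2].

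### 1.5 Outline

In **Section 2** we state the results we cite, define subsequential limits, and deduce Theorem 1.1 from three propositions. In **Section 3** we compare subsequential limits with the LQG metric up to constants. In **Section 4** we prove rigidity, and in **Section 5** we prove equicontinuity. **Appendix A** contains a deterministic construction used in Section 4.

## 2 Preliminaries

### 2.1 Basic notation

We write $|\cdot|$ for the $\ell^\infty$ norm and $|\cdot|_2$ for the Euclidean norm. Planar distances and diameters refer to $|\cdot|$. We write $B(z,s)$ for the open square $\{|x-z|<s\}$, and $U^\tau$ for the closed $\tau$-neighborhood of a set $U$. Rectangles are axis-parallel. A continuum is a nonempty compact connected set. We put
$$\mathbb A=\{1<|x|<10\},\qquad \mathbb A_0=\{2\le|x|\le9\},\qquad s_j=100^{-j}.$$

Fix a smooth radial function $\chi$ which equals $1$ for $|x|_2\le2$ and $0$ for $|x|_2\ge3$. Define $\rho$ by
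$$\Delta\big(\tfrac1{2\pi}\chi\log|\cdot|_2\big)=\delta_0-\rho .$$
Then $\rho$ is smooth and radial, is supported in $\mathbb A$, and has integral $1$.

### 2.2 Gaussian free field and the LQG metric

Let $h$ be a whole-plane GFF. Set
$$h_s(z)=\int\rho(x)h(z+sx)\,dx,\qquad w(z,s)=s^{\xi Q}e^{\xi h_s(z)},$$
and normalize $h$ by $h_1(0)=0$. Then $h(z+s\,\cdot)-h_s(z)$ has the law of $h$.

For an open rectangle $R$, let $h^R$ be the zero-boundary part of $h|_R$. It generates the same $\sigma$-algebra as $\Delta h|_R$, and it is independent of $h|_{\mathbb C\setminus\overline R}$ modulo constants. The harmonic part is determined by $h|_{R'\setminus\overline R}$ for any rectangle $R'\Supset R$.

Write $D=D_h$, and write $D(\cdot,\cdot;U)$ for its internal metric on an open set $U$. We use the following properties from [DFGPS20, GM21].

- **(L1)** $D$ is a length metric which induces the Euclidean topology, and closed $D$-bounded sets are compact. The geodesic between two fixed points is a.s. unique [MQ20].
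- **(L2)** $D(\cdot,\cdot;U)$ is determined by $h|_U$.
- **(L3)** A.s., for every continuous $f$, the $D_{h+f}$-length of a path is the integral of $e^{\xi f}$ against its $D_h$-length.
- **(L4)** For fixed $z$ and $s$, a.s. $D_h(z+sx,z+sy)=w(z,s)\,D_{h(z+s\cdot)-h_s(z)}(x,y)$ for all $x,y$.

Let $\mathsf R(A)$ be the event that both of the following hold:

- $D(u,v;\mathbb A)\le A$ for all $u,v\in\mathbb A_0$;
- every path which starts in $\mathbb A_0$ and reaches distance $1/2$ from its starting point has $D$-length at least $1/A$.

This event is determined by $h|_{\mathbb A}$, and its probability tends to $1$ as $A\to\infty$.

The next lemma is a special case of [GM21, Lemma 2.6].

**Lemma 2.1.** *For each $a>0$ there are $p,C>0$ with the following property. Let $x\in\mathbb C$ and let $J\subset\mathbb N$ be finite. For $j\in J$, let $G_j$ be an event of probability at least $1-p$ which is determined by $h$, modulo constants, on $\{s_j/3<|y-x|_2<15s_j\}$. Then with probability at least $1-Ce^{-a|J|}$, at least three quarters of the $G_j$ occur.*

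### 2.3 The Ginzburg–Landau field

We cite three results.

- **(G1)** (Brascamp–Lieb inequality [BL76]; see also [FS97].) If $g$ has finite support and sum zero, then $\mathbb E\exp(\sum g\phi)\le\exp(Cv(g))$. Here $v(g)$ is the variance of the same linear functional of the discrete GFF.
- **(G2)** ([NS97, GOS01].) Tested against smooth compactly supported functions of mean zero, $\phi(\lfloor r\,\cdot\rfloor)$ converges in law to $h$.
- **(G3)** ([M11, Theorem 1.2].) There are $C,c>0$ with the following property. Take a lattice rectangle of diameter $R$ and boundary values bounded by $(\log R)^3$. The field with these boundary values can be coupled with the zero-boundary field so that, with probability $1-O(R^{-c})$, their difference is discrete harmonic at all points at distance at least $CR^{1-c}$ from the boundary.

By (G1), the oscillation of $\phi$ on a box of size $O(r)$ is at most $(\log r)^2$, except with probability decaying faster than any power of $r$. Call such a box *tame* if the oscillation on its boundary is at most $(\log r)^2$. On $\mathbb Z^2$, $\Delta$ denotes the discrete Laplacian.

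**Lemma 2.2 (Decoupling).** *Let $R\Subset R'$ be open rectangles. On the event that $rR'$ is tame, the conditional law of $\Delta\phi|_{rR}$ given $\phi$ outside $rR'$ is within total variation distance $o(1)$ of its unconditional law. The $o(1)$ is deterministic.*

*Proof.* By the Gibbs property and (G3), the conditional law is within $o(1)$ of the law of $\Delta\phi|_{rR}$ under zero boundary conditions. Averaging over the boundary values shows that the unconditional law is too. ∎

We next define the averages $\phi_s$. Let $\mathfrak g$ be the potential kernel of $\mathbb Z^2$. It satisfies $\Delta\mathfrak g=\delta_0$ and $\mathfrak g(y)=\frac1{2\pi}\log|y|_2+\kappa_0+O(|y|^{-2})$. Put
$$G_s(y)=\chi(y/s)\big(\mathfrak g(y)-\kappa_0-\tfrac1{2\pi}\log s\big),\qquad \rho^{(s)}=\delta_0-\Delta G_s,\qquad \phi_s=\rho^{(s)}*\phi .$$
The kernel $\rho^{(s)}$ has sum $1$ and is supported in $\{2s-1\le|y|_2\le3s+1\}$. By Taylor expansion, $\rho^{(s)}(y)=s^{-2}\rho(y/s)+O(s^{-3})$. The reason for this choice is the identity
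$$\phi-\phi_s=G_s*\Delta\phi,\tag{2.1}$$
which shows that $\phi-\phi_s$ is a local function of $\Delta\phi$.

By (G1), $\operatorname{Var}\int g\phi^r\le C\|g\|_{L^2}^2$ for $g$ supported in a fixed compact set. Hence $\phi^r$ is tight in $H^{-2}_{\rm loc}$, and (G2) gives $\phi^r\to h$ in that space. Jointly with this, for each $s>0$,
$$\phi_{sr}(\lfloor r\,\cdot\rfloor)-\phi_r(0)\to h_s(\cdot)\quad\text{locally uniformly.}\tag{2.2}$$

### 2.4 Limit pairs

Let $\mathbb X$ be the space of pairs $(K,\nu)$, where $K\subset\mathbb C$ is a continuum and $\nu$ is a finite measure on $K$. With the Hausdorff and weak topologies, $\mathbb X$ is locally compact and second countable. Its closed subsets therefore form a compact metrizable space under Kuratowski convergence. We write $|\nu|$ for the total mass of $\nu$.

For $r,b>0$, a finite connected subgraph $\Gamma$ of $r^{-1}\mathbb Z^2$ defines an element of $\mathbb X$. The set $K$ is the union of its vertices and edges, and
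$$\nu=b^{-1}r^{-\xi Q}\sum_{v\in\Gamma}e^{\xi\phi^r(v)}\delta_v .$$
Let $\mathcal S_{r,b}$ be the set of all these elements.

A *limit pair* is a limit in law $(h,\mathcal S)$ of $(\phi^{r_n},\mathcal S_{r_n,b_n})$, where $r_n\to\infty$ and $b_n>0$. Every sequence $(r_n,b_n)$ with $r_n\to\infty$ has a subsequence which yields a limit pair. We use Skorokhod's theorem to make the convergence almost sure, and write $\mathcal S_n=\mathcal S_{r_n,b_n}$. Then:

- **(K1)** Each element of $\mathcal S$ is a limit of elements of $\mathcal S_n$.
- **(K2)** Any sequence of elements of $\mathcal S_n$ which stays in a bounded region and has bounded mass has a subsequence converging to an element of $\mathcal S$.

Let $\mathcal S|_U$ consist of the elements with $K\subset U$. Let $e^{\xi f}\mathcal S$ be obtained by multiplying each measure by $e^{\xi f}$. Restriction to an open set is continuous, and $e^{\xi f}\mathcal S$ is jointly continuous in $(f,\mathcal S)$. For a pair, "modulo constants" refers to the action $(h,\mathcal S)\mapsto(h+c,e^{\xi c}\mathcal S)$.

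Let $\Theta_{z,s}(h,\mathcal S)$ be the pair obtained by mapping $B(z,s)$ affinely onto $B(0,1)$, subtracting $h_s(z)$ from the field, and dividing all masses by $w(z,s)$. By stationarity and (2.2), it has the law of the limit pair along $(sr_n,b_n)$. In particular, its law does not depend on $z$.

For an event $\mathsf E$, we write $\mathsf E(z,s)$ for the event that $\Theta_{z,s}(h,\mathcal S)\in\mathsf E$. We call $\mathsf E$ *local* if it depends only on the restriction of the pair to $\mathbb A$.

For a connected open set $O$, define
$$\widetilde D(x,y;O)=\inf\{|\nu|:(K,\nu)\in\mathcal S|_O,\ x,y\in K\}.$$
A limit pair is *rigid with constant* $C_*\in[0,\infty)$ if almost surely
$$\widetilde D(\cdot,\cdot;O)\le C_*D(\cdot,\cdot;O)\quad\text{for all connected open }O,\tag{2.3}$$
$$|\nu|\ge C_*D(x,y)\quad\text{for all }(K,\nu)\in\mathcal S\text{ and }x,y\in K.\tag{2.4}$$

### 2.5 Proof of Theorem 1.1, assuming rigidity and equicontinuity

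We use two local events.

- $\mathsf F(t)$: each of the four rectangles obtained by rotating $[-6,6]\times[4,5]$ through multiples of $\pi/2$ contains the continuum of some $(K,\nu)\in\mathcal S$ which meets both short sides and has $|\nu|\le t$.
- $\mathsf C(t)$: every $(K,\nu)\in\mathcal S|_{\mathbb A}$ with $\operatorname{diam}K>1/2$ has $|\nu|\ge t$.

Both are closed conditions on $\mathcal S$. So lower bounds on their probabilities pass to limit pairs.

Let $p_0\in(0,1/4)$ be the constant fixed in Section 3.2. Let $u_k$ be the least $t$ for which $\mathcal S_{100^k,1}$ satisfies $\mathsf F(t)$ with probability at least $1-p_0$. Let $l_k$ be the greatest $t$ for which it satisfies $\mathsf C(t)$ with probability at least $1-p_0$. Then $0<l_k\le u_k<\infty$.

The next two propositions are proved in Sections 3 and 4, respectively.

**Proposition 2.3.** *There are $C_1$ and $m_0$ such that for each $m\ge m_0$ and all sufficiently large $k$, at least $m/2$ of the integers $j\in(m,2m]$ satisfy $l_{k-j}\le C_1l_k$.*

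**Proposition 2.4 (Rigidity).** *Suppose a limit pair satisfies the following condition.*

**(U)** *There is $t<\infty$ such that, for infinitely many $m$, at least $m/2$ of the integers $j\in(m,2m]$ satisfy $\mathbb P[\mathsf F(t)(0,s_j)]\ge1-p_0$.*

*Then the pair is rigid with some deterministic constant.*

We first deduce that one normalization works at all scales.

**Proposition 2.5.** *There is a slowly varying function $\mathfrak b_r$ such that every limit pair along $(r_n,\mathfrak b_{r_n})$ is rigid with constant $1$.*

*Proof.* Call a sequence $k_n\to\infty$ *controlled* if there is $t$ with the following property. For each large $m$ and then all large $n$, at least $m/2$ of the integers $j\in(m,2m]$ satisfy $u_{k_n-j}\le tu_{k_n}$.

*Step 1: controlled sequences.* Let $k_n$ be controlled, and pass to a subsequence along which $(100^{k_n},u_{k_n})$ yields a limit pair. This pair satisfies (U), so it is rigid with some constant $C_*$. By (L4), each $\Theta_{0,s_j}(h,\mathcal S)$ is rigid with the same constant.

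Apply (2.3) and (K1) in slightly lengthened copies of the four rectangles in the definition of $\mathsf F$. Apply (2.4) and (K2) in $\overline{\mathbb A}$. We obtain constants $c_2,C_2>0$, depending only on $\gamma$, such that for every fixed $j\ge0$,
$$c_2C_*\le\liminf_n\frac{l_{k_n-j}}{u_{k_n}}\le\limsup_n\frac{u_{k_n-j}}{u_{k_n}}\le C_2C_* .$$
Taking $j=0$ gives $C_*>0$. Call $k$ *balanced* if $u_k\le\Lambda l_k$, where $\Lambda=2C_2/c_2$. We have shown that, along the subsequence, $k_n-j$ is eventually balanced for each fixed $j\ge0$.

*Step 2: a controlled sequence exists.* By Proposition 2.3, for each large $m$ and all large $k$,
$$l_k\ge C_1^{-1}\min_{m<j\le2m}l_{k-j}.$$
Iterating gives $\liminf k^{-1}\log l_k\ge-m^{-1}\log C_1$. Since $m$ is arbitrary and $u_k\ge l_k$, it follows that $\log u_k+k/n\to\infty$ as $k\to\infty$, for each $n$.

Choose $k_n\ge n$ at which this sequence attains a new maximum. Then $u_{k_n-j}\le e^{j/n}u_{k_n}$, so $(k_n)$ is controlled. By Step 1, there are arbitrarily long runs of consecutive balanced integers.

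*Step 3: every sequence is controlled.* Suppose that $k_n-j$ is eventually balanced for each fixed $j\ge1$. For the indices $j$ given by Proposition 2.3,
$$u_{k_n-j}\le\Lambda l_{k_n-j}\le\Lambda C_1u_{k_n}.$$
So $(k_n)$ is controlled.

If infinitely many integers were unbalanced, we could take $k_n$ to be the first unbalanced integer after a balanced run of length $n$. This sequence would be controlled, contradicting Step 1. So all large integers are balanced, and every sequence $k_n\to\infty$ is controlled.

*Step 4: normalization.* Given $r_n\to\infty$, write $r_n=t_n100^{k_n}$ with $t_n\in[1,100)$. Along a subsequence, $t_n\to t$ and $(100^{k_n},u_{k_n})$ yields a rigid pair with constant $C_*>0$. The limit pair along $(r_n,u_{k_n})$ is its image under $\Theta_{0,t}$, so it is rigid with the same constant.

Let $X_r$ be the least mass of an element of $\mathcal S_{r,1}$ which meets both $\overline B(0,1)$ and $\mathbb C\setminus B(0,2)$. Let $X=D(\overline B(0,1),\partial B(0,2))$. Define $\mathfrak b_r$ by
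$$\mathbb E\frac{X_r}{X_r+\mathfrak b_r}=\mathbb E\frac X{X+1}.$$
Rigidity, (K1) and (K2) give $X_{r_n}/u_{k_n}\to C_*X$ in law. Hence $\mathfrak b_{r_n}/u_{k_n}\to C_*$, and normalizing by $\mathfrak b_{r_n}$ gives the constant $1$.

The same reasoning applies to $t_n'r_n$ whenever $t'_n$ converges in $(0,\infty)$, with the same $C_*$. So $\mathfrak b_{t'_nr_n}/\mathfrak b_{r_n}\to1$, which is slow variation. ∎

Set $\mathfrak a_r=r^{\xi Q}\mathfrak b_r$. The last ingredient is proved in Section 5.

**Proposition 2.6 (Equicontinuity).** *For all $T,\epsilon>0$,*
$$\lim_{\delta\to0}\limsup_{r\to\infty}\mathbb P\Big[\sup_{x,y\in B(0,T),\ |x-y|\le\delta}d^r(x,y)>\epsilon\mathfrak a_r\Big]=0 .$$

*Proof of Theorem 1.1.* By Propositions 2.5 and 2.6, the functions $\mathfrak a_r^{-1}d^r$ are tight for locally uniform convergence, with continuous limits. Take a joint subsequential limit $(h,\mathcal S,d)$, and realize the convergence almost surely.

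By (2.3) and (K1), $d\le D$. By (2.4) and (K2), lattice paths which stay in a bounded region cannot make $d(x,y)$ smaller than $D(x,y)$. A lattice path from near $x$ which leaves $B(0,T)$ has limiting normalized cost at least $D(x,\partial B(0,T))$. This tends to infinity with $T$, by (L1). Hence $d=D$. ∎

## 3 Comparison with the LQG metric up to constants

Throughout this section, $(h,\mathcal S)$ is a limit pair. We first prove a Markov property. We use it to show that every point is surrounded by many good annuli, and then we transfer paths across these annuli in both directions.

### 3.1 Markov property

**Lemma 3.1.** *Let $R\Subset R'$ be open rectangles, and regard the pair modulo constants.*

1. *Given $h$, the restrictions $\mathcal S|_R$ and $\mathcal S|_{\mathbb C\setminus\overline R}$ are independent.*
2. *Let $U$ be one of $R$, $\mathbb C\setminus\overline R$ and $R'\setminus\overline R$. Let $g\in C_c^\infty(U)$ have integral $1$. Then the conditional law of $e^{-\xi(h,g)}\mathcal S|_U$ given $h$ is determined by $(h-(h,g))|_U$.*

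*Proof.* Let $\mathcal I$ be the $\sigma$-algebra generated by $\Delta h|_R$ and by the sets $(e^{-\xi h_\epsilon}\mathcal S)|_{R_1}$, where $R_1$ ranges over open rectangles with $R_1^{4\epsilon}\subset R$. Let $\mathcal O$ be generated by $(h,\mathcal S)|_{\mathbb C\setminus\overline R}$ modulo constants.

By (2.1) and (2.2), any finite collection of generators of $\mathcal I$ is a limit of functions of $\Delta\phi|_{r_nR_2}$, for some $R_2\Subset R$. The generators of $\mathcal O$ are limits of functions of $\phi$ outside $r_nR$. So Lemma 2.2 implies that $\mathcal I$ and $\mathcal O$ are independent.

The field $h$ is determined by $h^R$, which is $\mathcal I$-measurable, and by $h|_{\mathbb C\setminus\overline R}$, which is $\mathcal O$-measurable. Therefore $\mathcal I$ and $\mathcal O$ remain independent given $h$. Their conditional laws depend only on $h^R$ and on $h|_{\mathbb C\setminus\overline R}$, respectively. Since $\mathcal S|_R$ can be recovered from $\mathcal I$ and $h|_R$, this proves (1) and the first two cases of (2).

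Now let $U=R'\setminus\overline R$, and let $q$ be the conditional probability given $h$ of an event for $e^{-\xi(h,g)}\mathcal S|_U$. By the first case, $q$ is a function of $h|_{R'}$, hence of $(h^R,h|_U)$. By the second case, $q$ is also a function of $h|_{\mathbb C\setminus\overline R}$, which is independent of $h^R$. Averaging over $h^R$ expresses $q$ as a function of $h|_U$. ∎

**Lemma 3.2.** *Let $R\subset B$ be open rectangles, and let $f\in C_c^\infty(B)$ be constant on $R$. Modulo constants, the law of*
$$\big(h+f,\ e^{\xi f}\mathcal S|_R,\ \mathcal S|_{\mathbb C\setminus\overline B}\big)$$
*has density $\exp\big((h,f)_\nabla-\frac12(f,f)_\nabla\big)$ with respect to the law of $(h,\mathcal S|_R,\mathcal S|_{\mathbb C\setminus\overline B})$.*

*Proof.* Normalize $h$ by a test function supported outside $\overline B$. By Lemma 3.1, the two restrictions are independent given $h$. Replacing $h$ by $h+f$ transforms the conditional law of the first by the constant factor $e^{\xi f}$, and leaves the conditional law of the second unchanged. Now apply the Cameron–Martin theorem to $h$. ∎

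### 3.2 Good annuli

Let $z_j(x)$ be the center of the half-open square of the grid $s_j\mathbb Z^2$ which contains $x$.

**Lemma 3.3.** *For each $\theta\in(0,1)$ there is $p(\theta)\in(0,1/2)$ with the following property. Let $\mathsf E$ be a local event. Let $J\subset(m,2m]$ be a set of at least $\theta m$ integers such that $\mathbb P[\mathsf E(0,s_j)]\ge1-p(\theta)$ for $j\in J$. Then with probability at least $1-C_{\theta,T}e^{-m}$,*
$$\text{for every }x\in B(0,T),\ \ \mathsf E(z_j(x),s_j)\text{ occurs for at least half of the }j\in J.\tag{3.1}$$

*Proof.* Fix $x$, write $p=p(\theta)$, and put $q_j=\mathbb P[\mathsf E(z_j(x),s_j)\mid h]$. By Lemma 3.1(2), $q_j$ is determined by $h$, modulo constants, on $z_j(x)+s_j\mathbb A$. Markov's inequality gives $\mathbb P[q_j\ge1-\sqrt p]\ge1-\sqrt p$.

Let $a=(1+4\log100)/\theta$. If $p$ is small, Lemma 2.1 shows that at least three quarters of the $q_j$ are at least $1-\sqrt p$, except with probability $Ce^{-a|J|}$.

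The annuli are nested, so by Lemma 3.1(1) the events are independent given $h$. The conditional probability that more than $|J|/4$ of those with $q_j\ge1-\sqrt p$ fail is at most $2^{|J|}p^{|J|/8}$. For small $p$ this is at most $e^{-a|J|}$.

The sequence $(z_j(x))_{j\in J}$ is determined by $z_{2m}(x)$, which takes $O_T(100^{4m})$ values. A union bound finishes the proof. ∎

We fix $p_0=p(1/2)/2$. Given $\mathsf E$ and $J$, we call $(z,s)$ *good* if $s=s_j$ and $z=z_j(x)$ for some $j\in J$ and $x\in B(0,T)$, and $\mathsf E(z,s)$ occurs. There are finitely many good pairs. Put
$$\omega_m=\sup\{D(u,v):u,v\in B(0,T+1),\ |u-v|\le20s_m\}.$$
Then $\omega_m\to0$ a.s. If $\mathsf E\subset\mathsf R(A)$, every good pair has $w(z,s)\le A\omega_m$.

For a continuum $\Gamma$, let $\widehat\Gamma$ be the complement of the unbounded component of $\mathbb C\setminus\Gamma$.

**Lemma 3.4.** *Let $\Gamma_1,\dots,\Gamma_N$ be continua of diameter at most $\tau$. If the sets $\widehat\Gamma_i$ cover a path from $x$ to $y$, then some connected union of the $\Gamma_i$ comes within distance $\tau$ of both $x$ and $y$.*

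*Proof.* Keep only the maximal sets $\widehat\Gamma_i$, without repetition. They still cover the path, so they contain a chain from $x$ to $y$ in which consecutive members intersect. If two continua are disjoint, their filled sets are disjoint or nested. So consecutive continua in the chain intersect. ∎

### 3.3 Lower bound

Let $\mathscr V$ consist of the four rotations of $[2,3]\times[-3,3]$ through multiples of $\pi/2$. A path from $B(0,1)$ to $\partial B(0,3)$ has a subpath which lies in some $V\in\mathscr V$ and joins its two long sides.

**Lemma 3.5.** *Suppose that (3.1) holds for an event $\mathsf E\subset\mathsf R(A)$. Let $c\ge0$ be a constant for which (2.4) holds with $c$ in place of $C_*$. Let $(K,\nu)\in\mathcal S|_{B(0,T)}$ and $x,y\in K$.*

*Then there are good pairs $(z_i,t_i)$ and elements $(K_i,\nu_i)\in\mathcal S$, for $1\le i\le N$, as follows. Each $K_i$ lies in $z_i+t_iV$ for some $V\in\mathscr V$, and contains points $x_i,y_i$ on the two long sides. With $y_0=x$ and $x_{N+1}=y$,*
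$$|\nu|\ge\sum_{i=1}^N|\nu_i|+c\sum_{i=0}^ND(y_i,x_{i+1}),\qquad A\sum_{i=1}^Nw(z_i,t_i)\ge D(x,y)-(A^2+2)\omega_m .\tag{3.2}$$

*Proof.* By (K1), there are simple lattice paths $P_n$ in $B(0,T)$, with endpoints converging to $x$ and $y$, whose masses are at most $|\nu|+o(1)$.

Explore $P_n$ in steps. At the start of each step, choose a good $(z,s)$ such that the current point is within $s/2$ of $z$. Then follow $P_n$ until it hits $\partial B(z,3s)$ or ends.

The squares $B(z,4s)$ for the pairs used cover $P_n$. The boundary of each has $D$-diameter at most $Aw(z,s)$. By Lemma 3.4, the $D$-distance between the endpoints of $P_n$ is at most $2\omega_m$ plus the sum of $Aw(z,s)$ over the distinct pairs used. The last step, if it is incomplete, contributes at most $A^2\omega_m$.

For each distinct pair used in a completed step, keep one rectangle crossing from one such step. Index the kept crossings in the order in which $P_n$ traverses them. Their number is bounded independently of $n$. Cut $P_n$ into vertex-disjoint pieces, consisting of these crossings and the parts between them.

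Along a subsequence, the list of pairs is constant, and by (K2) all the pieces converge. Applying the bound with constant $c$ to the limits of the intermediate pieces gives (3.2). ∎

*Proof of Proposition 2.3.* Choose $A$ with $\mathbb P[\mathsf R(A)]\ge1-p_0$. Suppose a limit pair satisfies $\mathbb P[\mathsf C(1)(0,s_j)]\ge1-p_0$ for at least $m/2$ integers $j\in(m,2m]$.

Apply Lemmas 3.3 and 3.5 with $\mathsf E=\mathsf R(A)\cap\mathsf C(1)$, $T=11$ and $c=0$. Each kept crossing has $|\nu_i|\ge w(z_i,t_i)$. So with probability at least $1-Ce^{-m}$,
$$A|\nu|\ge D(x,y)-(A^2+2)\omega_m\quad\text{for all }(K,\nu)\in\mathcal S|_{B(0,11)}\text{ and }x,y\in K.$$
Hence there are $c_1>0$ and $m_0$, depending only on $\gamma$, such that the following holds with probability greater than $1-p_0$ when $m\ge m_0$. Every $(K,\nu)\in\mathcal S$ with $K\subset\overline{\mathbb A}$ and $\operatorname{diam}K\ge1/2$ has $|\nu|>c_1$.

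Put $C_1=2/c_1$, and suppose the proposition fails for some $m\ge m_0$. Then there are $k_n\to\infty$ and a fixed set of at least $m/2$ indices $j$ such that $l_{k_n-j}>b_n:=C_1l_{k_n}$. A limit pair along $(100^{k_n},b_n)$ satisfies the hypothesis above. By (K2), $l_{k_n}\ge c_1b_n=2l_{k_n}$ for large $n$ in the subsequence, which is impossible. ∎

### 3.4 Upper bound

**Lemma 3.6.** *Assume (U). There is a deterministic $C_0<\infty$ such that a.s., for every connected open $O$, the function $\widetilde D(\cdot,\cdot;O)$ satisfies the triangle inequality and is at most $C_0D(\cdot,\cdot;O)$.*

*Proof.* Choose $A$ with $\mathbb P[\mathsf R(A)]\ge1-p_0$, and put $\mathsf E=\mathsf R(A)\cap\mathsf F(t)$. By Lemma 3.3 and the Borel–Cantelli lemma, a.s. for every $T$ the property (3.1) holds for arbitrarily large $m$.

Let $(z,s)$ be good. By (K1), for large $n$ the lattice approximations of the four crossings in $\mathsf F(t)(z,s)$ form a connected subgraph. It surrounds $\overline B(z,3s)$ and has mass at most $5t\,w(z,s)$. We call it a *frame*.

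Let $P$ be a path of finite $D$-length $\ell$. Explore it as in the proof of Lemma 3.5. Each completed step has $D$-length at least $w(z,s)/A$. So the frames of the pairs used have total mass at most $5tA(\ell+\omega_m)$.

By Lemma 3.4, some of these frames form a connected subgraph which comes within $20s_m$ of both ends of $P$. It also lies within $20s_m$ of $P$. Let $n\to\infty$ and then $m\to\infty$, using (K2) and the fact that $\mathcal S$ is closed. We obtain an element of $\mathcal S$ which is contained in $P$, contains its endpoints, and has mass at most $5tA\ell$. This proves the bound with $C_0=5tA$.

For the triangle inequality, take two elements of $\mathcal S|_O$ whose continua share a point $x$. We may assume that neither continuum is a single point. For large $m$ and then large $n$, the lattice approximations of both meet a frame around $x$. This frame lies in $O$ and has mass at most $5tA\omega_m$. Take the union of the three subgraphs, and let $n\to\infty$ and then $m\to\infty$. ∎

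## 4 Rigidity

We now prove Proposition 2.4. Assume (U), and let $C_*$ be the least deterministic constant for which (2.3) holds almost surely. It is finite by Lemma 3.6. We must prove (2.4), and we may assume that $C_*>0$.

### 4.1 Shortcuts

Let $V\in\mathscr V$ and $0<\delta<\min(C_*,1)$, and let $V^+$ be the interior of $V^\delta$. Define the *shortcut event* $\mathsf S_{V,\delta}$ as follows. There are $(K,\nu)\in\mathcal S$ with $K\subset V$, and points $x',y'\in K\cap\partial V$ with $|x'-y'|\ge\delta$, such that
$$|\nu|\le(C_*-\delta)D(x',y';V^+).$$
This event is determined by the pair on $V^+$, modulo constants.

**Proposition 4.1.** *For all such $V$ and $\delta$,*
$$\lim_{m\to\infty}\frac1m\sum_{m<j\le2m}\mathbb P[\mathsf S_{V,\delta}(0,s_j)]=0 .$$

*Proof of Proposition 2.4, assuming Proposition 4.1.* Let $c_*\in[0,C_*]$ be the largest constant which can replace $C_*$ in (2.4). Suppose that $c_*<C_*$, and fix $0<\delta<\min(C_*-c_*,1)$.

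Choose $A$ with $\mathbb P[\mathsf R(A)]\ge1-p_0$. Let $\mathsf E$ be the event that $\mathsf R(A)$ occurs and none of the four events $\mathsf S_{V,\delta}$ occurs. By Proposition 4.1, Lemma 3.3 applies with $\theta=1/2$ for all large $m$.

Apply Lemma 3.5 with $c=c_*$. The kept crossings satisfy
$$|\nu_i|\ge(C_*-\delta)D(x_i,y_i),\qquad D(x_i,y_i)\ge w(z_i,t_i)/A .$$
By (3.2) and the triangle inequality for $D$,
$$|\nu|\ge c_*D(x,y)+(C_*-\delta-c_*)A^{-2}\big(D(x,y)-(A^2+2)\omega_m\big).$$
Letting $m\to\infty$ and then $T\to\infty$ contradicts the maximality of $c_*$. ∎

The rest of this section proves Proposition 4.1. Suppose it fails for some $V$ and $\delta$. We first show that an annulus is likely to contain a small shortcut. We then lower the field along two channels, so that a geodesic which visits the annulus has to use the shortcut. By Lemma 3.2 this changes probabilities by a bounded factor. Summing over annuli will show that $C_*$ is not optimal.

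### 4.2 Steering a geodesic through a shortcut

There is $\beta\in(0,1)$ such that, for infinitely many $m$, at least $\beta m$ integers $j\in(m,2m]$ satisfy $\mathbb P[\mathsf S_{V,\delta}(0,s_j)]\ge\beta$. Put $p=p(\beta/2)$.

Choose $n_0$ with $(1-\beta)^{n_0}<p/8$, and fix distinct points $\zeta_1,\dots,\zeta_{n_0}\in\partial B(0,5)$. For a small $\lambda=s_{i_0}$, set
$$V_i=\zeta_i+\lambda V,\qquad V_i^+=\zeta_i+\lambda V^+,\qquad \mathsf S^*=\bigcup_i\mathsf S_{V,\delta}(\zeta_i,\lambda).$$

As $\lambda\to0$, the restrictions of $h$ to the sets $V_i^+$, each taken modulo constants, become independent in total variation. To see this, apply the Markov property in fixed disjoint squares around the $\zeta_i$. After subtracting its value at $\zeta_i$, each harmonic part agrees on $V_i^+$ with a Cameron–Martin shift whose norm tends to $0$.

By Lemma 3.1, the shortcut events in the $V_i$ are independent given $h$, and their conditional probabilities are functions of these restrictions. So we can fix $\lambda$, independently of $j$, such that
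$$\mathbb P[\mathsf S^*(0,s_j)]\ge1-p/4\quad\text{whenever}\quad\mathbb P[\mathsf S_{V,\delta}(0,\lambda s_j)]\ge\beta .\tag{4.1}$$
Let $J_m$ be the set of $j\in(m,2m]$ for which the second inequality holds. Then $|J_m|\ge\beta m/2$ for infinitely many $m$. From now on we consider only such $m$.

We next describe the modifications of the field, at unit scale. Put
$$Z=\overline B(0,6),\qquad \kappa=D(\partial B(0,2),\partial B(0,3)),\qquad D_{\mathbb A}=D(\cdot,\cdot;\mathbb A).$$
Given $f$, we write $D'$ and $D'_{\mathbb A}$ for the corresponding metrics of $h+f$.

A *task* is a tuple $(i,p_1,p_2,x_1,x_2)$ such that
$$p_1,p_2\in\partial Z,\quad D_{\mathbb A}(p_1,p_2)\ge2\kappa,\quad x_1,x_2\in\partial V_i,\quad|x_1-x_2|\ge\delta\lambda .$$
A *device* is a tuple $(i,f,L,T_1,T_2,\epsilon,\sigma)$. Here $f\le0$ is smooth, is compactly supported in $\{4<|x|<6\}$, and equals $-L$ near $V_i$. The sets $T_1,T_2\subset\mathbb A$ are disjoint and compact, and $\epsilon,\sigma>0$.

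A device *solves* a task with the same index $i$ if the following hold.

- **(D1)** For $k=1,2$, the interior of $T_k$ contains $p_k$ and $x_k$, and $T_k$ has $D'_{\mathbb A}$-diameter less than $\epsilon$.
- **(D2)** $C_*D'_{\mathbb A}(T_1,T_2)>(C_*-\delta)e^{-\xi L}D(x_1,x_2;V_i^+)+(2C_*+1)\epsilon$.
- **(D3)** $D'_{\mathbb A}(p_1,p_2)<\sigma<\kappa$. Every path which starts on $\partial Z$ and has $D'$-length at most $\sigma$ stays in $\{3\le|x|\le7\}$. If such a path joins two points of $\partial Z$ at $D_{\mathbb A}$-distance at least $\kappa$, then it meets both $T_1$ and $T_2$.

These conditions depend only on $h|_{\mathbb A}$. The next lemma is proved in Appendix A.

**Lemma 4.2.** *There is a deterministic sequence of devices such that, almost surely, all tasks are solved by finitely many of them.*

Choose $N$ and then $A$ so that, with probability at least $1-p/2$, the following all hold:

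- every task is solved by one of the first $N$ devices;
- $|(h,f)_\nabla|\le A$ for each of these devices;
- $\mathsf R(A)$ occurs.

Let $\mathsf G$ be the intersection of this event with $\mathsf S^*$. It is local, and $\mathbb P[\mathsf G(0,s_j)]\ge1-p$ for $j\in J_m$. Let $\epsilon_0>0$ be the least value of $\epsilon$ among the first $N$ devices.

Fix distinct points $x,y$, and let $P$ be the $D$-geodesic between them, parametrized by length. Consider a square $B=B(z,10s)$ with $x,y\notin\overline B$. Let $\mathcal H(z,s)$ be the event that there is a time interval $I$ with $P(I)\subset B$ whose endpoints $u,v\in B$ satisfy
$$\widetilde D(u,v;B)\le C_*|I|-\epsilon_0w(z,s).\tag{4.2}$$
Put $W(z,s)=w(z,s)/D(x,y)$.

**Lemma 4.3.** *There is a constant $C_3$, independent of $x,y,z,s$, with the following property. If $\Psi\ge0$ is determined by the pair outside $\overline B$, modulo constants, then*
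$$\mathbb E\big[\Psi\,W(z,s);\ \mathsf G(z,s),\ P\cap B(z,s)\ne\emptyset\big]\le C_3\,\mathbb E\big[\Psi\,W(z,s);\ \mathcal H(z,s)\big].$$

*Proof.* We use the coordinates given by $\Theta_{z,s}$, so that $B=B(0,10)$ and $w=1$.

*Step 1: choosing a device.* Suppose that $\mathsf G$ occurs and $P$ meets $B(0,1)$. Let $p_1,p_2$ be $D$-closest points of $\partial Z$ to $x$ and $y$, respectively, and put $a=D(x,p_1)+D(y,p_2)$. The geodesic crosses $\{2\le|\cdot|\le3\}$ twice, so
$$D(x,y)\ge a+2\kappa .$$
In particular $D(p_1,p_2)\ge2\kappa$. Let $(K,\nu)$ be a shortcut in some $V_i$, with endpoints $x_1,x_2$. These data form a task, which is solved by one of the first $N$ devices.

For a given device, let $\mathcal G$ be the event that all of the following hold:

- $P$ meets $B(0,1)$ and $|(h,f)_\nabla|\le A$;
- the device solves a task which arises as above from a shortcut in its own rectangle $V_i$.

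The $N$ events $\mathcal G$ cover the event on the left side of the lemma. Each is determined by $h$ and $\mathcal S|_R$, where $R\supset V_i$ is an open rectangle on which $f=-L$.

*Step 2: the new geodesic.* On $\mathcal G$, let $P'$ be a $D'$-geodesic from $x$ to $y$. Since $D'\le D$, condition (D3) gives
$$D'(x,y)<a+\sigma<D(x,y).$$
So $P'$ meets $Z$. Let $p_1'$ and $p_2'$ be its first and last points in $Z$.

The parts of $P'$ before $p_1'$ and after $p_2'$ have the same length for $D$ and $D'$. Their total length lies in $[a,a+\sigma)$. Therefore the middle part has $D'$-length less than $\sigma$, and
$$D(p_1',p_2')>D(x,y)-a-\sigma>\kappa .$$
By (D3), the middle part lies in $\mathbb A$ and meets both $T_1$ and $T_2$. So $P'$ has a segment in $\mathbb A$, with time interval $I$, whose endpoints are some $u\in T_1$ and $v\in T_2$. In particular $|I|\ge D'_{\mathbb A}(T_1,T_2)$.

The rescaled shortcut has mass $e^{-\xi L}|\nu|$. By (D1) and (D2),
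$$C_*D'_{\mathbb A}(u,x_1)+e^{-\xi L}|\nu|+C_*D'_{\mathbb A}(x_2,v)\le C_*|I|-\epsilon_0 .\tag{4.3}$$

*Step 3: change of measure.* Let $\mathcal H'$ be the following event, which is determined by $h$ and $\mathcal S|_R$. The geodesic $P$ has a segment in $B$, with time interval $I$ and endpoints $u,v$, and there are $(K,\nu)\in\mathcal S|_R$ and $x_1,x_2\in K$, such that
$$C_*D_{\mathbb A}(u,x_1)+|\nu|+C_*D_{\mathbb A}(x_2,v)\le C_*|I|-\epsilon_0 .$$
By (2.3) and the triangle inequality for $\widetilde D$, we have $\mathcal H'\subset\mathcal H$ almost surely.

By (4.3), the transformation of Lemma 3.2 maps $\mathcal G$ into $\mathcal H'$. It preserves $\Psi$. It preserves $w$, because the supports of $f$ and $\rho$ are disjoint. It does not increase $D(x,y)$, so it does not decrease $W$. On the image of $\mathcal G$, the density in Lemma 3.2 is at most $\exp(A+\frac12(f,f)_\nabla)$. Hence
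$$\mathbb E[\Psi W;\mathcal G]\le e^{A+(f,f)_\nabla/2}\,\mathbb E[\Psi W;\mathcal H].$$
Sum over the $N$ devices. The constant is independent of $s$, since the Dirichlet norm is scale invariant. ∎

### 4.3 Proof of Proposition 4.1

Fix $\eta\in(0,C_*)$ with
$$\eta<\frac{\epsilon_0}{1600\,AC_3}.\tag{4.4}$$

*Step 1: a nearly extremal event.* We claim that there are a rational open square $O$ and distinct rational points $x,y\in O$ such that, with positive probability,
$$D(x,y)<D(x,\partial O)\quad\text{and}\quad\widetilde D(x,y;O)>(C_*-\eta)D(x,y).\tag{4.5}$$
Suppose not. By continuity, a.s. $\widetilde D(x,y;O)\le(C_*-\eta)D(x,y)$ for every rational square $O$ and all $x,y\in O$ which satisfy the first inequality. Subdivide any path in an open set into sufficiently short pieces, and use the triangle inequality. This gives (2.3) with constant $C_*-\eta$, which is a contradiction.

Fix such $O,x,y$. Let $\Psi\in[0,1]$ be a continuous function of the two ratios
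$$D(x,y)/D(x,\partial O)\qquad\text{and}\qquad\widetilde D(x,y;O)/D(x,y)$$
which is positive exactly on the event (4.5). Then $\mathbb E\Psi>0$, and $P\subset O$ when $\Psi>0$.

Choose a deterministic compact set $\mathcal K\subset O\setminus\{x,y\}$ as follows. If $\vartheta$ denotes the fraction of its time which $P$ spends in $\mathcal K$, then $\mathbb E[\Psi\vartheta]\ge\frac12\mathbb E\Psi$. Let $\mathcal Z_j=\{z_j(u):u\in\mathcal K\}$.

*Step 2: removing the dependence on a small square.* Let $j\in J_m$ and $z\in\mathcal Z_j$, with $m$ large. Put $B=B(z,10s_j)$ and $B'=\overline B(z,11s_j)$. Replace $\widetilde D(x,y;O)$ by
$$\min\big\{\widetilde D(x,y;O\setminus\overline B),\ \ \widetilde D(x,B';O\setminus\overline B)+\widetilde D(y,B';O\setminus\overline B)\big\}.$$
Make the analogous replacements for $D(x,y)$ and $D(x,\partial O)$, using paths which avoid $\overline B$. Let $\Psi_{z,j}$ be the resulting value of $\Psi$. It is determined by the pair outside $\overline B$, modulo constants.

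None of the three distances increases under this replacement. For $\widetilde D$, this follows by cutting approximating lattice paths at their first and last visits to $B'$ and applying (K2). By the triangle inequality and (2.3), each distance decreases by at most $1+C_*$ times the $D(\cdot,\cdot;O)$-diameter of $B'$. Consequently,
$$e_m:=\max_{j\in J_m,\ z\in\mathcal Z_j}|\Psi_{z,j}-\Psi|\longrightarrow0\quad\text{a.s. and in }L^1 .\tag{4.6}$$

*Step 3: the total gain is small.* Fix $j\in J_m$. Divide $\mathcal Z_j$ into $400$ classes such that the squares $B(z,10s_j)$ in each class are disjoint. Within a class, the time intervals given by the events $\mathcal H(z,s_j)$ are disjoint.

Since (4.2) implies $\epsilon_0w\le C_*|I|$, we always have
$$\epsilon_0\sum_{z\in\mathcal Z_j}W(z,s_j)\mathbf 1_{\mathcal H(z,s_j)}\le400\,C_* .$$
When $\Psi>0$, we can do better. Apply (4.2) on the intervals from one class, and (2.3) on the rest of $P$. This gives
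$$\widetilde D(x,y;O)\le C_*D(x,y)-\epsilon_0\sum_{z\text{ in the class}}w(z,s_j)\mathbf 1_{\mathcal H(z,s_j)} .$$
By (4.5), the previous bound therefore improves to $400\eta$ when $\Psi>0$. Using (4.6), we obtain, uniformly in $j\in J_m$,
$$\sum_{z\in\mathcal Z_j}\mathbb E\big[\Psi_{z,j}W(z,s_j);\ \mathcal H(z,s_j)\big]\le\frac{400\eta}{\epsilon_0}\,\mathbb E\Psi+o(1).\tag{4.7}$$

*Step 4: the geodesic meets many good annuli.* On $\mathsf G(z,s)$, the boundary of $B(z,4s)$ has $D$-diameter at most $Aw(z,s)$. So $P$ spends at most this much time in $B(z,4s)$.

By Lemma 3.3, with probability tending to $1$ the event $\mathsf G(z_j(u),s_j)$ occurs for at least half of the $j\in J_m$, for every $u\in\mathcal K$. Integrating over the times at which $P$ is in $\mathcal K$ gives
$$\frac1{|J_m|}\sum_{j\in J_m}\sum_{z\in\mathcal Z_j}W(z,s_j)\,\mathbf 1\{\mathsf G(z,s_j),\ P\cap B(z,s_j)\ne\emptyset\}\ge\frac{\vartheta}{2A}.$$
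Multiply this by $(\Psi-e_m)_+$, which is at most every $\Psi_{z,j}$, and take expectations. Apply Lemma 4.3 and (4.7) to the left side, and let $m\to\infty$. We obtain
$$\frac1{4A}\,\mathbb E\Psi\le\frac{400\,C_3\eta}{\epsilon_0}\,\mathbb E\Psi .$$
This contradicts (4.4). ∎

## 5 Equicontinuity

It remains to prove Proposition 2.6. We bound the coarse field and the cost of rectangle crossings at all scales, and then chain the crossings together.

Fix a small $\zeta>0$. In this section we use lattice units and write $L=\log(r/s)$. Both lemmas below concern large $r$, scales $s\ge r^\zeta$, and $L\ge L_0(\zeta)$. In this range, a union bound over polynomially many boxes of size at least $r^{\zeta/2}$ shows that they are all tame, except with probability $o(e^{-3L})$.

We record two consequences of (G1).

First, $\phi_a-\phi_b=(G_b-G_a)*\Delta\phi$. The gradient of $G_b-G_a$ is $O(1/|y|)$ and is supported in $\{a\le|y|\le4b\}$. So, for disjoint intervals $(a_i,b_i)$ with $a_{i+1}\ge2a_i$,
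$$\mathbb E\exp\Big(t\sum_i(\phi_{a_i}-\phi_{b_i})(z)\Big)\le\exp\Big(Ct^2\sum_i\big(1+\log(b_i/a_i)\big)\Big).\tag{5.1}$$

Second, $\phi_s(v)-\phi_s(v')$ is sub-Gaussian with variance parameter $O(|v-v'|^2/s^2)$ when $|v-v'|=O(s)$. By Dudley's bound, the oscillation of $\phi_s$ on a box of size $O(s)$ has Gaussian tails, uniformly in $s$.

### 5.1 The coarse field

**Lemma 5.1.** *For each $z\in\mathbb Z^2$,*
$$\mathbb P\big[\phi_s(z)-\phi_r(z)\ge(2+3\zeta)L\big]\le e^{-(2+\zeta/2)L}.$$

*Proof.* Let $M$ be a large constant. Put $a_i=s(100M)^{i-1}$ and $b_i=Ma_i$, and let $k\le L/\log M$ be maximal with $a_{k+1}\le r$. Write
$$\phi_s(z)-\phi_r(z)=\sum_{i=1}^kX_i+Y,\qquad X_i=\phi_{a_i}(z)-\phi_{b_i}(z).$$

*The remainder.* By (5.1), $Y$ is sub-Gaussian with variance parameter $O(k+\log M)$. Taking $M$ large and then $L_0$ large gives $\mathbb P[Y\ge\zeta L]\le e^{-3L}$.

*Large values of the $X_i$.* Put $t=4/\zeta$ and $H=C't\log M$, with $C'$ large. Since
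$$\sum_i(X_i-H)_+=\max_{I\subset\{1,\dots,k\}}\sum_{i\in I}(X_i-H),$$
summing (5.1) over $I$ gives $\mathbb E\exp\big(t\sum_i(X_i-H)_+\big)\le2^k$. Hence $\mathbb P[\sum_i(X_i-H)_+\ge\zeta L]\le e^{-3L}$.

*The truncated variables.* By (2.2), as $r\to\infty$ each $X_i$ converges in law to a centered Gaussian of variance $\log M+O(1)$. Also, $X_i$ is a function of $\Delta\phi$ on $B(z,4b_i)$, while the variables with larger index are determined by $\phi$ outside $B(z,5b_i)$.

By Lemma 2.2, when $B(z,5b_i)$ is tame, the conditional expectation of $e^{2(X_i\wedge H)}$ given the field outside this box is at most $CM^2$. Here $C$ does not depend on $M$. Conditioning successively for $i=1,2,\dots,k$ gives
$$\mathbb E\Big[e^{2\sum_i(X_i\wedge H)};\ \text{all these boxes are tame}\Big]\le(CM^2)^k\le e^{(2+\zeta)L}$$
for large $M$. So, on the tame event, $\sum_i(X_i\wedge H)\ge(2+\zeta)L$ has probability at most $e^{-(2+\zeta)L}$.

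Adding the bounds proves the lemma. ∎

### 5.2 Crossings of rectangles

An *$s$-domino* is a $2s\times s$ or $s\times2s$ rectangle with corners in $s\mathbb Z^2$. A *crossing* of a domino is a lattice path in it which joins its short sides.

**Lemma 5.2.** *Let $s$ be a power of $2$, and let $z$ be a corner of an $s$-domino. With probability at least $1-e^{-3L}$, the domino has a crossing $P$ such that*
$$\sum_{v\in P}e^{\xi(\phi(v)-\phi_s(z))}\le e^{\zeta L}\mathfrak a_s .$$

*Proof.* Let $M$ be a power of $2$ within a factor $2$ of $L^{3/2}$, and put $\ell=s/M$. For large $r$ we have $\ell\ge r^{\zeta/2}$.

Call a square of the grid $\ell\mathbb Z^2$ *open* if each of the four $\ell$-dominoes containing it has a crossing of cost at most $A\mathfrak a_\ell$ for the weights $e^{\xi(\phi-\phi_\ell)}$. Given $p>0$, Proposition 2.5, (K1) and (2.2) allow us to choose $A$ so that a square is open with probability at least $1-p$ for all large $\ell$.

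By (2.1), whether a square is open depends only on $\Delta\phi$ within distance $6\ell$ of its center. Take $k$ squares for which the concentric boxes of radius $8\ell$ are disjoint. By Lemma 2.2, the probability that all $k$ are closed, and that their concentric boxes of radius $7\ell$ are tame, is at most $(2p)^k$.

Suppose the domino is horizontal, and discard its top and bottom rows of squares. If there is no left-right chain of side-adjacent open squares, then there is a top-bottom chain of closed squares in which diagonal steps are allowed. There are at most $2M8^k$ such chains of length $k\ge M-2$. Each contains at least $k/C$ squares which are separated as above. For small $p$, an open chain therefore exists except with probability $Ce^{-cM}+o(e^{-3L})$.

The four crossings associated with an open square form a connected set, and side-adjacent squares share a domino. So an open chain yields a crossing of the $s$-domino whose cost for the weights $e^{\xi(\phi-\phi_\ell)}$ is at most $CM^2A\mathfrak a_\ell$. By regular variation, $\mathfrak a_\ell\le C\mathfrak a_s$.

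Finally, (5.1) and the oscillation bound show that $|\phi_\ell(v)-\phi_s(z)|\le\zeta L/(2\xi)$ throughout the domino, except with probability $CM^2e^{-cL^2/\log M}$. Increasing $L_0$ finishes the proof. ∎

### 5.3 Proof of Proposition 2.6

Apply Lemmas 5.1 and 5.2 to all dyadic $s\in[r^\zeta,2\delta r]$ and all $s$-dominoes in $B(0,(T+1)r)$. There are $O(e^{2L})$ dominoes at each scale. We also use the Gaussian tail of the oscillation of $\phi_r$ on this box.

Outside an event whose probability tends to $0$ with $\delta$, uniformly for large $r$, each of these dominoes has a crossing whose cost for the weights $e^{\xi(\phi-\phi_r(0))}$ is at most
$$\mathfrak a_s\,e^{(2\xi+C\zeta)L}\le C\,\mathfrak a_r\,(s/r)^{\xi(Q-2)-C\zeta}.\tag{5.2}$$
The inequality uses regular variation, and the constant multiplying $\zeta$ depends only on $\xi$. Since $Q>2$, the last exponent is positive for small $\zeta$.

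Let $s_{\min}\asymp r^\zeta$ be the smallest of these scales. If $z$ is a point of $s_{\min}\mathbb Z^2$ within distance $s_{\min}$ of $v$, then $\phi(v)-\phi_{s_{\min}}(z)$ is sub-Gaussian with variance parameter $O(\zeta\log r)$. Together with Lemma 5.1, this gives
$$\phi(v)-\phi_r(0)\le(2+C\sqrt\zeta)\log r\quad\text{for all }v\in B(0,(T+1)r),$$
outside another event of small probability. So any path with $O(s_{\min})$ vertices in this box has cost at most $r^{2\xi+C\sqrt\zeta}$. For small $\zeta$, this is $o(\mathfrak a_r)$.

For a dyadic square $S$, let $X_S$ be the union of the chosen crossings of its four halves. This set is connected, and it meets $X_{S'}$ for each dyadic child $S'$ of $S$. If two squares of the same size share a side, the crossing of their union meets both of the corresponding sets.

Starting from any vertex, we can therefore reach $X_S$ for the smallest relevant square $S$ containing it at cost $o(\mathfrak a_r)$. We can then move up through the ancestors of $S$ to a square of side comparable to $\delta r$. Two vertices at distance at most $\delta r+1$ lie in squares of this size which are joined by a bounded number of adjacent squares.

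Summing (5.2) over scales, we find that the supremum in Proposition 2.6 is at most $(C\delta^c+o(1))\mathfrak a_r$ for some $c>0$. ∎

## Appendix A. Proof of Lemma 4.2

Fix a countable family of smooth functions with values in $[0,1]$ with the following property. For every compact set inside an open set, some member equals $1$ near the compact set and is supported in the open set.

We use the devices for which:

- $f$ is an integer combination of three members of this family, and $L$ is an integer;
- $T_1$ and $T_2$ are finite unions of closed rational squares;
- $\epsilon$ and $\sigma$ are rational.

There are countably many of these. For a fixed realization of $h$, the tasks form a compact set, and the tasks solved by a given device form a relatively open set. So it suffices to solve a single task $(i,p_1,p_2,x_1,x_2)$.

*Step 1: two arcs.* Let $\mathcal Y=\{4<|x|<6\}\setminus V_i$. Choose disjoint simple polygonal arcs $\alpha_k$ from $p_k$ to $x_k$, for $k=1,2$, which lie in $\mathcal Y$ except for their endpoints. This is possible because $\alpha_1$ joins two different boundary components of $\mathcal Y$, and so does not disconnect it.

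By continuity of the internal metrics, we can choose $\tau\in(0,1/4)$ so small that the following hold.

1. $V_i^{2\tau}\subset V_i^+$, and the sets $\alpha_1^\tau$ and $\alpha_2^\tau$ are more than $2\tau$ apart.
2. Two points of $\partial Z$ are at $D_{\mathbb A}$-distance less than $\kappa$ if they are within $\tau$ of each other, or if both lie in the same set $\alpha_k^{2\tau}$.
3. If $u\in\alpha_1^\tau\cap V_i^{2\tau}$ and $v\in\alpha_2^\tau\cap V_i^{2\tau}$, then $C_*D(u,v;V_i^+)\ge(C_*-\delta/2)D(x_1,x_2;V_i^+)$.

*Step 2: the device.* Choose a rational $\sigma\in(0,\kappa)$ so small that every path which starts in $\mathbb A_0$ and reaches distance $\tau$ from its starting point has $D$-length greater than $\sigma$.

Let $g_0$ be supported in $V_i^\tau$ and equal to $1$ on an open rectangle $R\supset V_i$. Choose $L$ and then $\epsilon<\sigma/4$ such that
$$e^{-\xi L}D(x_1,x_2;R)<\sigma/2,\qquad(2C_*+1)\epsilon<\tfrac\delta2e^{-\xi L}D(x_1,x_2;V_i^+).\tag{A.1}$$

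Choose $T_k\subset\alpha_k^\tau$ containing $\alpha_k$ in its interior, and a compact subarc $\alpha_k'\subset\alpha_k\cap\mathcal Y$. We can do this so that every point of $T_k$ is within $D_{\mathbb A}$-distance $\epsilon/4$ of $\alpha_k'$. Let $g_k$ equal $1$ near $\alpha_k'$ and be supported in $T_k\cap\mathcal Y$. Put
$$f=-Lg_0-L'(g_1+g_2).$$
By (L3), for large $L'$ each $\alpha_k'$ has $D'_{\mathbb A}$-diameter less than $\epsilon/4$. Since $f\le0$, this proves (D1). Together with (A.1), it also gives $D'_{\mathbb A}(p_1,p_2)<\sigma$.

*Step 3: condition (D3).* The choice of $\sigma$ has the following consequence.

> $(*)$ A path of $D'$-length at most $\sigma$ cannot move a distance $\tau$ from a point of $\mathbb A_0$ while avoiding $T_1\cup T_2\cup V_i^\tau$ after leaving that point.

Thus a path of $D'$-length at most $\sigma$ which starts on $\partial Z$, or in $T_1$, stays in $\{3\le|x|\le7\}$.

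Suppose such a path joins two points of $\partial Z$ and avoids $T_2$. If one endpoint lies outside $\alpha_1^{2\tau}$, then it is more than $\tau$ away from $T_1\cup V_i^\tau$. By $(*)$, the whole path then stays within $\tau$ of that endpoint. Otherwise both endpoints lie in $\alpha_1^{2\tau}$. In either case, item 2 shows that the endpoints are at $D_{\mathbb A}$-distance less than $\kappa$. The same argument applies to a path which avoids $T_1$. This proves (D3).

*Step 4: condition (D2).* Consider a path in $\mathbb A$ from $u\in T_1$ to $v\in T_2$ which meets $T_1\cup T_2$ only at its endpoints. If its $D'$-length exceeds $\sigma$, then by (A.1) it exceeds $e^{-\xi L}D(x_1,x_2;V_i^+)$.

Suppose instead that its $D'$-length is at most $\sigma$. By item 1, from each of its points the path moves a distance greater than $\tau$ in at least one direction. By $(*)$, each of its points therefore lies in $V_i^{2\tau}$. Along the path we have $f\ge-L$, so its $D'$-length is at least $e^{-\xi L}D(u,v;V_i^+)$.

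Using item 3, we conclude in both cases that
$$C_*D'_{\mathbb A}(T_1,T_2)\ge(C_*-\delta/2)e^{-\xi L}D(x_1,x_2;V_i^+).$$
By (A.1), this implies (D2). ∎
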